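# Communication with Indefinite Causal Orders: a Characterization by Positive Semidefinite Rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Processes with indefinite causal orders (ICOs) can save exponentially many qubits over one-way communication, but the known saving disappears once the players interact. We determine the communication power of general ICOs up to a polynomial. For any number of players, the cost of a task is polynomially related to the logarithm of the least positive semidefinite rank of a behaviour that solves it. In particular, the log-rank conjecture holds for bounded-error protocols without causal order. We also exhibit a total Boolean function for which ICOs need exponentially less communication than any entanglement-assisted interactive quantum protocol. These results follow from a synthesis theorem. For each causal type on $n$ qubits, a single process with $\mathrm{poly}(n)$ slots is valid on all input channels and approximates every state of that type when given a suitable Boolean oracle. Its proof extends no-signalling probabilistically checkable proofs to coherent queries.

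## 1 Introduction

### 1.1 Context and Motivations

A *higher-order quantum process* takes quantum channels as arguments. It need not use them in a definite order, as shown by the quantum switch [Chiribella et al. 2013] and by general process matrices [Oreshkov et al. 2012].

Barsse, Péchoux and Perdrix [2026] designed a programming language aimed at the computational power of such processes. They interpret it in the category $\mathbf{Caus}[\mathbf{CPM}]$ [Kissinger and Uijlen 2019], which contains all process matrices and their analogues at every order. They show that it expresses a subclass of the quantum circuits with quantum control, or **QC-QC**s [Wechs et al. 2021]. This raises a prior question: how much power is there to be captured?

We answer it for *communication complexity*. Several players hold inputs and act in laboratories connected by an input-independent process. The cost is the number of qubits entering and leaving the laboratories. Guérin et al. [2016] showed that the quantum switch can be exponentially cheaper than one-way communication. They also observed that a short two-way classical protocol solves their task.

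The obstacle to stronger protocols is *validity*. A process must give normalized probabilities for all channels that could be plugged into it, including those that no player intends to use. Positive functionals that are normalized only on the intended channels are much easier to write down. We show that this weaker condition suffices, at polynomial cost, once the players encode their operations suitably.

### 1.2 Overview

Suppose that a player wishes to contribute a positive semidefinite (PSD) matrix obeying certain affine constraints. We store the matrix in a Boolean oracle and place one copy of the oracle in each of her laboratories. We then decode it in three stages.

*Classical decoding.* Low-degree tests force any no-signalling channel to give answers that are locally consistent with a legal table, except with exponentially small probability.

*Coherent decoding.* To recover a matrix in a completely positive way, the table must be read in superposition. We hide each index in a random curve and test the coherence of randomly chosen laboratories. Errors on few laboratories are then independent of the index, and errors on many laboratories have negligible weight. The affine constraints therefore survive almost exactly.

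*Completion.* Convex duality supplies a small completely positive correction that makes the constraints exact on all channels. The first two stages only call laboratories in parallel and postselect. The correction removes the postselection.

### 1.3 Summary of Contributions

**Synthesis theorem.** For each causal type on $n$ qubits, one process with $\mathrm{poly}(n)$ slots of $\mathrm{poly}(n)$ qubits prepares any state of that type from a Boolean oracle, with error $2^{-n}$ (Theorem 4.1).

**Characterization.** A behaviour of PSD rank $r$ requires $\log r$ qubits of communication with ICOs. It can be approximated with $\mathrm{polylog}(r)$ qubits (Theorem 5.1). Processes of order higher than two give at most a polynomial further saving.

**A log-rank theorem.** Every Boolean matrix of real rank $R$ has a bounded-error ICO protocol of cost $\mathrm{polylog}(R)$ (Corollary 5.2). The conjecture of Lovász and Saks [1988] asks for this bound with ordinary deterministic protocols. To our knowledge, it is open even for ordinary bounded-error quantum protocols.

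**An exponential advantage over interaction.** An explicit total function has ICO cost $\mathrm{polylog}(m)$, whereas ordinary quantum protocols need $\Omega(m^{1/3})$ qubits, with any number of rounds and any shared entanglement (Theorem 5.3).

### 1.4 Related Work

Communication advantages of the quantum switch were found by Feix et al. [2015] and Guérin et al. [2016]; see Costa et al. [2026] for a review. Abbott et al. [2024] study the query complexity of general processes. Araújo, Guérin and Baumeler [2017] define a time-complexity model, in which Shmueli [2026] gives efficient algorithms for problems not known to be in BQP.

PSD rank was introduced by Fiorini et al. [2012] and Gouveia et al. [2013]. The former relate it to one-way protocols that compute a matrix in expectation. Postselection with input-independent success probability underlies the partition bound [Jain and Klauck 2010] and the efficiency bounds [Laplante et al. 2012]. Our separating function is due to Chattopadhyay et al. [2020]. Its quantum lower bound is due to Anshu et al. [2019] and Sinha and de Wolf [2019].

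For unitaries, synthesis from a Boolean oracle is now possible with efficient ordinary circuits [OpenAI 2026]. Theorem 4.1 covers all types, but makes no claim about time. It does not use that result.

Our classical decoder is a variant of the no-signalling proofs of Kalai, Raz and Rothblum [2014], from whom we take the comparison of two lines through a plane. It uses the standard certificate for vanishing on a cube [Ben-Sasson and Sudan 2008]. Hiding an index in a curve goes back to Beaver and Feigenbaum [1990], and the coherent version is a polynomial quantum code [Aharonov and Ben-Or 1997]. Duality with no-signalling channels appears in Chiribella and Ebler [2016]. The new ingredients are the soundness of coherent decoding against no-signalling channels and its use to construct valid processes.

## 2 Processes and Protocols

Logarithms are in base two, and $[n]=\{1,\dots,n\}$. We write $A\succeq B$ when $A-B$ is PSD, and CP for completely positive.

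### 2.1 State Spaces and Processes

A *laboratory* is a slot for a channel from $\mathbb C^a$ to $\mathbb C^b$. Its *size* is $\log(ab)$. We identify channels with their Choi matrices. A *product channel* on a list of laboratories is a tensor product of one channel for each.

Let $\mathsf{NS}$ be the set of PSD matrices that are real affine combinations of product channels. These are the no-signalling channels.

**Definition 2.1 (State space).** A *state space* of dimension $r$ is a bounded set
$$\mathcal S=\{A\in\mathcal A: A\succeq0\}$$
containing a positive definite matrix, where $\mathcal A$ is an affine space of Hermitian $r\times r$ matrices.

The states of any object of $\mathbf{Caus}[\mathbf{CPM}]$ form a state space. A type built from $n$ occurrences of the qubit type with $\otimes$ and $\multimap$ has dimension $2^n$.

**Definition 2.2 (Process).** A *process with values in $\mathcal S$* is a CP map on the joint Choi matrices of a list of laboratories that sends every product channel into $\mathcal S$.

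Such a map sends all of $\mathsf{NS}$ into $\mathcal S$. When $\mathcal S$ is a set of all channels, this is the usual notion of supermap.

### 2.2 Communication Protocols

There are $s$ players, with inputs $x=(x_1,\dots,x_s)$ ranging over a product of finite sets. A *behaviour* is a conditional distribution $P(z|x)$ on a finite output set.

**Definition 2.3 (Protocol).** An *ICO protocol* consists of:

- a list of laboratories, each owned by one player;
- for each laboratory, a channel depending only on its owner's input;
- matrices $W_z\succeq0$ such that $\sum_z\operatorname{Tr}(W_zN)=1$ for **every** product channel $N$.

Its behaviour is $P(z|x)=\operatorname{Tr}(W_zN_x)$, where $N_x$ is the product channel chosen on input $x$. Its *cost* is the total size of its laboratories.

Thus $\sum_zW_z$ is a process matrix, and $z$ is delivered to the global future. Giving a player several laboratories is the analogue of allowing several rounds.

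**Definition 2.4 (PSD rank).** The *PSD rank* $\operatorname{psd}(P)$ is the least $r$ such that
$$P(z|x)=\operatorname{Tr}\big[G_z\,(A_{1,x_1}\otimes\dots\otimes A_{s,x_s})\big]\tag{1}$$
for some $G_z\succeq0$ and PSD matrices $A_{j,x_j}$ of size $r_j\le r$.

For a nonnegative matrix $M$, the usual PSD rank $\operatorname{psd}(M)$ is the least size of PSD factors with $M_{xy}=\operatorname{Tr}(A_xB_y)$. For two players, write $P_z=(P(z|x,y))_{x,y}$. Then
$$\max_z\operatorname{psd}(P_z)\le\operatorname{psd}(P)\le\sum_z\operatorname{psd}(P_z).\tag{2}$$
The first inequality follows by a partial trace. For the second, use $\bigoplus_zA^z_x$ and $\bigoplus_z(B^z_y)^{\mathsf T}$, with $G_z$ the unnormalized maximally entangled state of block $z$.

We use four standard facts about matrices. PSD rank is subadditive. It is submultiplicative under the entrywise product $\circ$. It is at most the number of distinct rows. Finally, $\operatorname{psd}(M\circ M)\le\operatorname{rank}M$ for real $M$.

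## 3 Decoding from No-Signalling Channels

### 3.1 Experiments and Queries

An *experiment* is a circuit that calls every laboratory once, in parallel. Unused laboratories receive a fixed state, and their outputs are discarded. Every $N\in\mathsf{NS}$ is a channel, so an experiment on $N$ produces genuine probabilities and PSD states.

These quantities are linear in $N$. Hence **a linear identity between them, even across different experiments, holds on $\mathsf{NS}$ as soon as it holds on product channels**. We call this *transfer*.

For $f:\{0,1\}^{k-1}\to\{0,1\}$, let $O_f$ be the $k$-qubit unitary channel $|u,b\rangle\mapsto|u,b\oplus f(u)\rangle$. A *classical query* sends $|u,0\rangle$ to a laboratory and measures the last output qubit. A value with several bits is read from a *block* of laboratories, one per bit.

We pack several functions into one $f$ by adding a function name and a bit position to each query. The soundness arguments do not depend on this formatting.

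### 3.2 Classical Decoding

Let $\mathcal W\subseteq\Sigma^U$ be a nonempty set of tables, with $U$ and $\Sigma$ finite. A tuple $(b_1,\dots,b_\ell)$ is *legal* at positions $(u_1,\dots,u_\ell)$ if some $w\in\mathcal W$ has $w(u_j)=b_j$ for all $j$.

**Proposition 3.1 (Classical decoding).** *For all $\ell,h\ge1$ there is a randomized experiment, making only classical queries, with $\ell$ ports and an accept/reject flag. Port $j$ takes a position $u_j\in U$ and returns a symbol. The number and size of the laboratories are polynomial in $\ell,h,\log|U|,\log|\Sigma|$. Moreover:*

1. *For each $w\in\mathcal W$ there is an $f$ such that, with $O_f$ in every laboratory, the flag always accepts and port $j$ returns $w(u_j)$.*
2. *Given an initial random allocation of the laboratories, the flag and the individual ports use disjoint laboratories and independent coins. Only port $j$ uses $u_j$.*
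3. *For all $N\in\mathsf{NS}$ and all positions, the probability of accepting with an illegal tuple is at most $2^{-h}$.*

The proof is in Appendix A.

### 3.3 Coherent Decoding

For a linear form $\varphi(M)=\sum_{i,j}\alpha_{ij}M_{ij}$ with complex coefficients, put $\|\varphi\|_1=\sum_{i,j}|\alpha_{ij}|$.

**Proposition 3.2 (Coherent decoding).** *Let $n\ge2$, $0<\eta\le1/2$ and $\emptyset\ne\mathcal V\subseteq\{\pm1\}^n$. Let $\varphi_1,\dots,\varphi_J$ be linear forms with $\|\varphi_a\|_1\le1$ and $|\varphi_a(vv^{\mathsf T})|\le\eta$ for all $v\in\mathcal V$. There is a CP map $\Phi$ from the Choi matrices of $T$ laboratories on $k$ qubits to $n\times n$ matrices, with $T,k\le\mathrm{poly}(\log(nJ/\eta))$, such that:*

1. *For each $v\in\mathcal V$ there is an $f$ with $\Phi(O_f^{\otimes T})=vv^{\mathsf T}$.*
2. *For all $N\in\mathsf{NS}$, we have $\Phi(N)_{11}\le1$ and $|\varphi_a(\Phi(N))|\le6\eta$ for all $a$.*

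The proof is in Appendix B. The polylogarithmic dependence on $1/\eta$ is essential, because $\eta$ will be inverse polynomial in the dimension.

## 4 Synthesis

**Theorem 4.1 (Synthesis).** *Let $\mathcal S$ be a state space of dimension $r$, and let $0<\varepsilon\le1/2$. There is a process $\Psi$ with values in $\mathcal S$, on $T$ laboratories of $k$ qubits, where*
$$T,k\le\big(\log(2r/\varepsilon)\big)^{O(1)},$$
*with the following property. For every $A\in\mathcal S$ there is a Boolean function $f$ such that*
$$\Psi(O_f^{\otimes T})\succeq(1-\varepsilon)A.$$
*The implied constant is absolute.*

Equivalently, the output is $(1-\varepsilon)A+\varepsilon A'$ for some $A'\in\mathcal S$. Only the preparation is approximate: the process is exactly valid on all channels. The proof is in Appendix C.

## 5 Communication Complexity

### 5.1 Main Result

**Theorem 5.1 (Characterization).** *Let $P$ be an $s$-player behaviour of PSD rank $r$.*

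1. *Every ICO protocol with behaviour $P$ has cost at least $\log r$.*
2. *For $0<\varepsilon\le1/2$, there is an ICO protocol of cost $s\,(\log(2rs/\varepsilon))^{O(1)}$ whose behaviour satisfies $P'(z|x)\ge(1-\varepsilon)P(z|x)$ for all $z,x$.*

In particular, $P'$ is within total variation distance $\varepsilon$ of $P$ on every input. The theorem therefore covers functions, promise problems, relations and sampling tasks. Its proof, in Appendix D, applies Theorem 4.1 to each player.

For a possibly partial two-player Boolean function $F$, let $\mathrm{ICO}(F)$ be the least cost of computing $F$ with error at most $1/3$. Let $r(F)$ be the least PSD rank of a behaviour with this error. Then
$$\log r(F)\le\mathrm{ICO}(F)\le\big(\log(4r(F))\big)^{O(1)}.$$
For the upper bound, take $\varepsilon=1/10$ and the majority of five copies on disjoint laboratories.

The theorem also handles higher orders. Suppose that each player supplies a state of an arbitrary causal type on at most $n$ qubits, and that a morphism of $\mathbf{Caus}[\mathbf{CPM}]$ combines these into an outcome. The behaviour has the form (1) with $r\le2^n$. A second-order process therefore approximates it at cost $s\cdot\mathrm{poly}(n+\log(s/\varepsilon))$.

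### 5.2 The Log-Rank Theorem

**Corollary 5.2.** *Let $F$ be a total two-player Boolean function whose matrix has real rank $R\ge1$. For $0<\varepsilon\le1/2$, it has an ICO protocol with error at most $\varepsilon$ and cost $(\log(2R/\varepsilon))^{O(1)}$.*

*Proof.* The matrices $F$ and $1-F$ equal their entrywise squares and have ranks at most $R$ and $R+1$. By (2), the behaviour that outputs $F(x,y)$ has PSD rank at most $2R+1$. Apply Theorem 5.1. ∎

### 5.3 An Exponential Advantage over Interaction

For $x,y\in\{0,1\}^{\binom m2}$, orient the complete graph on $[m]$ as follows. For $u<v$, the edge points to $v$ exactly when $x_{uv}\oplus y_{uv}=1$. Let $\mathrm{Sink}_m(x,y)=1$ if some vertex has only incoming edges.

Write $Q^*$ for quantum communication complexity with error $1/3$, unlimited rounds and unlimited shared entanglement. Anshu et al. [2019] proved that $Q^*(\mathrm{Sink}_m)=\Omega(m^{1/3})$.

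**Theorem 5.3 (Exponential advantage).** *The total function $\mathrm{Sink}_m$ satisfies*
$$\mathrm{ICO}(\mathrm{Sink}_m)=(\log m)^{O(1)},\qquad\text{whereas}\qquad Q^*(\mathrm{Sink}_m)=\Omega(m^{1/3}).$$

The upper bound is proved in Appendix D.

**Remark 5.4 (Quantum control does not suffice).** After padding, a **QC-QC** consists of steps separated by fixed isometries. At each step a control label selects the laboratory applied to a target register, and each branch selects each laboratory once.

Alice can run such a circuit, sending the target and the label to Bob and back at every step. Controlled on the label, the owner applies a unitary dilation of the selected channel, with a separate environment for each laboratory. This simulates a protocol of cost $c$ with $O(c^2)$ qubits. Hence **QC-QC**s, including those implemented by Barsse et al., need cost $\Omega(m^{1/6})$ for $\mathrm{Sink}_m$.

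**Remark 5.5 (Scope).** The results concern all valid process matrices. We do not claim that our processes are purifiable, physically realizable or efficiently describable, and the exponents are not optimized. The laboratories of one player share her input but have no private side channel, unlike those of Hoffreumon and Oreshkov [2021]. The lower bound in Theorem 5.3 does allow private memory.

## Appendix A. Classical Decoding

We first record two elementary facts. If $\mathbb F$ is a field of characteristic two with $q$ elements, and $p$ is a univariate polynomial of degree at most $q-2$, then
$$p(0)=\sum_{\lambda\ne0}p(\lambda).\tag{3}$$

**Lemma A.1.** *If $L+h$ pass/fail results are exchangeable, then the probability that the first $L$ pass and the last $h$ fail is at most $(h/L)^h$, read as $1$ when $h=0$.*

*Proof.* This is one of $\binom{L+h}{h}\ge(L/h)^h$ disjoint, equally likely events. ∎

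**Proof of Proposition 3.1.** We may assume $\Sigma=\{0,1\}$, by reading the bits of a symbol on separate ports and mapping unused bit strings to a fixed symbol. Padding the tables with zeros, we may assume $U=\{0,1\}^m$ with $m\ge2$.

Put $D=2m\ell$. Let $q$ be the least power of two exceeding $D^2+1$, let $\mathbb F=\mathbb F_q$, and put $L=8qh^2$.

*Encoding.* Let $g_w:\mathbb F^m\to\mathbb F$ be the multilinear extension of $w$. Write $z=(z_1,\dots,z_\ell)\in(\mathbb F^m)^\ell$, with scalar coordinates $z^{(c)}$.

Let $\chi_0(z,b)$ be the multilinear polynomial whose value at a Boolean point is $0$ if $b$ is legal at $z$, and $1$ otherwise. For $j\in[\ell]$, let $\chi_j(z,b)=b_j^2-b_j$.

For $w\in\mathcal W$, each polynomial $\chi_j(z,g_w(z_1),\dots,g_w(z_\ell))$ has degree at most $D$ and vanishes on the Boolean cube. Dividing by the polynomials $(z^{(c)})^2-z^{(c)}$ leaves a multilinear remainder, which must be zero. Thus
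$$\chi_j\big(z,g_w(z_1),\dots,g_w(z_\ell)\big)=\sum_c\big((z^{(c)})^2-z^{(c)}\big)Q_{w,j,c}(z),$$
where every $Q_{w,j,c}$ has degree at most $D$.

Define the *view* $Y_w(z)=(g_w(z_1),\dots,g_w(z_\ell),Q_w(z))$, and put
$$E_j\big(z,(b,Q)\big)=\chi_j(z,b)-\sum_c\big((z^{(c)})^2-z^{(c)}\big)Q_{j,c}.$$
Each $E_j$ has total degree at most $D$, and $E_j(z,Y_w(z))=0$ for all $z$. If $z$ is Boolean and all $E_j(z,(b,Q))$ vanish, then $b$ is Boolean and legal at $z$.

The oracle stores $g_w$ and $Q_w$. Reading a view takes $\ell+1$ blocks.

*The experiment.* Take $(\ell+1)(Lq+hq^2)$ blocks of equal length and permute them uniformly at random. Every read below uses its own block, at a fixed place in the permuted list.

A *line test* chooses independent uniform $p,a\in\mathbb F^{m\ell}$ and reads the view at $p+\lambda a$ for every $\lambda\in\mathbb F$. It passes if all the answers agree with a single $Y_w$. The flag accepts if $L$ independent line tests pass.

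For each $e\in[2h]$, port $j$ chooses a uniform $a_{e,j}\in\mathbb F^m$. It queries $g$ at $u_j+\lambda a_{e,j}$ for all $\lambda\ne0$, and sums the answers to obtain $b_{e,j}$. It returns the bit occurring more than $h$ times among these sums, or $0$ if there is none.

Property 2 holds by construction, and property 1 follows from (3).

*Soundness.* Write $u=(u_j)_j$, $a_e=(a_{e,j})_j$ and $b_e=(b_{e,j})_j$. Call a pair $\{e,e'\}$ *good* if $b_e=b_{e'}$ and this tuple is legal at $u$.

If the output is illegal, no legal tuple occurs more than $h$ times among the $b_e$. Sort the $b_e$ so that equal tuples are consecutive, and match place $i$ with place $i+h$. This gives a perfect matching of $[2h]$ with no good pair.

Fix a perfect matching. Extend the experiment by reading, for each matched pair, the views at
$$u+\lambda a_e+\mu a_{e'},\qquad(\lambda,\mu)\ne(0,0).$$
On the two axes, reuse the values of $g$ read by the ports. All other reads use spare blocks, of which there are enough. By transfer, the joint law of the flag and the $b_e$ is unchanged.

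Each row $\mu\ne0$ and each column $\lambda\ne0$ of this grid has an independent uniform base point and direction. We can therefore apply the line test to it. We claim that the pair is good if all these $2(q-1)$ tests pass.

Let $Y(\lambda,\mu)$ denote the answers. Interpolating $D+1$ of the rows gives a polynomial map $Y^*$ of degree at most $D$ in each variable. The column tests imply $Y^*=Y$ whenever $\lambda\ne0$. The row tests then imply the same for $\lambda=0$, $\mu\ne0$. By (3), both $b_e$ and $b_{e'}$ consist of the first $\ell$ coordinates of $Y^*(0,0)$.

Moreover, $E_j(u+\lambda a_e,Y^*(\lambda,0))$ has degree at most $D^2<q-1$ in $\lambda$. It vanishes for all $\lambda\ne0$, so it vanishes at $0$. The common tuple is thus legal, which proves the claim.

Now choose one row or column for each of the $h$ pairs. These lines and the $L$ lines of the flag are independent and identically distributed, and they use disjoint, randomly allocated blocks. Their results are exchangeable on product channels, and hence on $\mathsf{NS}$ by transfer.

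There are at most $(2h)^h$ matchings and $(2q)^h$ choices of lines. By Lemma A.1, the probability of accepting with an illegal output is at most
$$(2h)^h(2q)^h(h/L)^h=2^{-h}.\qquad∎$$

## Appendix B. Coherent Decoding

We prove Proposition 3.2. Split each form into the forms given by the real and imaginary parts of its coefficients. Since $vv^{\mathsf T}$ is real, both satisfy the hypotheses. It therefore suffices to prove the bound $3\eta$ for real coefficients.

### B.1 Construction

Put
$$m=\lceil\log n\rceil,\qquad t=\lceil\log(17n^2/\eta)\rceil,\qquad\theta=2^{-t}.$$
Let $q$ be the least power of two with $q\ge tm+2$. Put $\mathbb F=\mathbb F_q$, $d=q-1$ and $L=16td^2$. Identify $[n]$ with a subset of $\{0,1\}^m\subseteq\mathbb F^m$.

*Sharing an index.* List the nonzero field elements as $\lambda_1,\dots,\lambda_d$. For $i\in[n]$, let $\mathcal D_i$ be the law of $(y_1,\dots,y_d)$, where
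$$y_a=i+\sum_{l=1}^t\lambda_a^{\,l}\gamma_l$$
and the $\gamma_l\in\mathbb F^m$ are independent and uniform. By invertibility of Vandermonde matrices, any $t$ of the $y_a$ are independent and uniform.

For $v\in\mathcal V$, let $g_v$ be the multilinear extension of the bits $(1-v_i)/2$, padded with zeros. Fix an $\mathbb F_2$-linear map $\pi:\mathbb F\to\mathbb F_2$ with $\pi(1)=1$, and put $\hat v(y)=(-1)^{\pi(g_v(y))}$. By (3),
$$\prod_{a=1}^d\hat v(y_a)=v_i\quad\text{on the support of }\mathcal D_i.\tag{4}$$

*The tables.* Number the pairs $(i,j)$ as $e=1,\dots,n^2$. The table $w_v$, over the alphabet $\theta\mathbb Z\cap[-1,1]$, contains:

- every sign $\hat v(y)$, for $y\in\mathbb F^m$;
- every product $c_e=v_iv_j$;
- for each form $\varphi(M)=\sum_e\alpha_eM_e$, the partial sums $\sum_{e'\le e}\alpha_{e'}c_{e'}$ rounded towards zero, denoted $s_e$.

With $s_0=0$, each table satisfies
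$$|s_e-s_{e-1}-\alpha_ec_e|\le2\theta,\qquad|s_{n^2}|\le\eta.\tag{5}$$

Apply Proposition 3.1 to these tables, with $h=2t$ and $2(L+d)+3$ ports. The probability of accepting with an illegal tuple is then at most $\theta^2$. The oracle for $v$ stores the encoding of $w_v$ and the function $\pi\circ g_v$.

*Phase queries.* Given a register holding $y$, a *phase query* coherently prepares $|y\rangle|-\rangle$ as a query to $\pi\circ g_v$ and calls a laboratory. It then XORs the query string into the address part of the output, and discards the output.

For any single channel in the laboratory, this acts on the register as
$$|y\rangle\langle y'|\mapsto\kappa(y,y')\,|y\rangle\langle y'|,\qquad\kappa(y,y)=1.$$
For the oracle of $v$, we have $\kappa(y,y')=\hat v(y)\hat v(y')$.

*Units.* Form $L+d$ *units*, each consisting of one new laboratory and two ports. Three ports remain spare.

To *probe* a unit at $(y,y')$, prepare a qubit in $|+\rangle$ and make a phase query at $y$ or $y'$ according to that qubit. Also read the entries $\hat v(y),\hat v(y')$ on the two ports. Let $b,b'\in\{\pm1\}$ be the signs of the answers, with $\operatorname{sign}0=1$, and apply $\operatorname{diag}(b,b')$ to the qubit. On a product channel, its state is then
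$$\frac12\begin{pmatrix}1&\zeta\\\bar\zeta&1\end{pmatrix},\qquad\zeta=bb'\kappa(y,y').\tag{6}$$
A *coherence test* probes a unit at a uniform pair and measures the qubit in the basis $|\pm\rangle$. It passes on $|+\rangle$.

*The map.* An independent uniform permutation designates $L$ test units and $d$ numbered data units. Run independent coherence tests on the test units. Let $\mathsf{acc}$ be the event that they all pass and the flag accepts.

Prepare the unnormalized vector $\sum_{y\in(\mathbb F^m)^d}|y\rangle$, and apply a phase query to its $a$-th register using data unit $a$. The unused ports read a fixed position. Keep the unnormalized state on $\mathsf{acc}$, and conjugate it by
$$\sum_{i,y}\mathcal D_i(y)\,|i\rangle\langle y|.$$
The result is $\Phi(N)$. Inserting $N$ into a fixed circuit, selecting a branch and conjugating are all CP operations, so $\Phi$ is CP.

On product channels,
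$$\Phi(N)_{ij}=\mathbb E\Big[1_{\mathsf{acc}}\prod_{a=1}^d\kappa_a(y_a,y'_a)\Big],\qquad y\sim\mathcal D_i,\ y'\sim\mathcal D_j\text{ independent}.\tag{7}$$
For the oracle of $v$, every test passes and (4) gives $\Phi(N)=vv^{\mathsf T}$. This proves property 1. The number and size of the laboratories are polynomial in $\log(nJ/\eta)$.

### B.2 Bounding the Errors

Fix $N\in\mathsf{NS}$ and one of the real forms $\varphi$. For each $e=(i,j)$, we consider an auxiliary experiment.

The flag and the tests are as before. Data unit $a$ is probed at $(y_a,y'_a)$, with $y,y'$ as in (7). The spare ports are numbered $0,1,2$. Port $2$ reads $c_e$. The entries $s_{e-1}$ and $s_e$ are read on the ports given by the parities of their indices. Denote the answers by $\tilde c_e,\tilde s_{e-1},\tilde s_e$, where $\tilde s_0$ is defined to be $0$.

Let $\omega$ record all coins and classical outcomes, and let $p(\omega)$ be its probability. Let $\rho_\omega\succeq0$ be $2^d$ times the unnormalized state of the $d$ data qubits on this record.

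For disjoint $S,S'\subseteq[d]$, let $\xi_{S,S'}$ be the product vector with factors $|1\rangle-|0\rangle$ on $S$, $|1\rangle$ on $S'$, and $|0\rangle$ elsewhere. For a function $Z$ of the record, define
$$[Z;S,S']_e=\sum_{\omega\in\mathsf{acc}}Z(\omega)\langle0^d|\rho_\omega|\xi_{S,S'}\rangle,\qquad\|Z\|_e^2=\sum_{\omega\in\mathsf{acc}}p(\omega)|Z(\omega)|^2.$$
On product channels, (6) gives
$$[Z;S,S']_e=\mathbb E\Big[1_{\mathsf{acc}}\,Z\prod_{a\in S}(\zeta_a-1)\prod_{a\in S'}\zeta_a\Big].\tag{8}$$

**Lemma B.1.** *If $|S|\le t$, then $\big|[Z;S,S']_e\big|\le(2d)^{-|S|}\|Z\|_e$.*

*Proof.* Write $\xi=\xi_{S,S'}$. By (6) and transfer, we have $\langle0^d|\rho_\omega|0^d\rangle=p(\omega)$ and
$$\sum_{\omega\in\mathsf{acc}}\langle\xi|\rho_\omega|\xi\rangle=4^{|S|}\Pr\big[\mathsf{acc},\text{ and every qubit of }S\text{ is measured as }|-\rangle\big].$$
Since $|S|\le t$, the units in $S$ are probed at independent uniform pairs. On product channels, their results and those of the $L$ tests are exchangeable, because the units were randomly permuted. By transfer, this also holds for $N$.

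Lemma A.1 now bounds the displayed sum by $(4t/L)^{|S|}=(2d)^{-2|S|}$. Apply Cauchy–Schwarz, first for each PSD matrix $\rho_\omega$ and then over $\omega$. ∎

Let $\sigma=\prod_ab_ab'_a$ be the product of the signs read by the data units. By (7), (8) and transfer,
$$\Phi(N)_e=[\sigma;\emptyset,[d]]_e.$$
In particular, Lemma B.1 gives $\Phi(N)_{11}\le1$.

Expand $\prod_a(1+(\zeta_a-1))$, grouping the subsets of size at least $t$ by their $t$ smallest elements. By (8) and transfer,
$$\Phi(N)_e=\mu_e(\sigma)+\sum_{|S|=t}\big[\sigma;S,\{a:a>\max S\}\big]_e,\qquad\text{where }\ \mu_e(Z)=\sum_{|S|<t}[Z;S,\emptyset]_e.$$
By Lemma B.1, the sum over $|S|=t$ has modulus at most $\binom dt(2d)^{-t}\le\theta$. The same lemma gives
$$|\mu_e(Z)|\le\Big(1+\frac1{2d}\Big)^d\|Z\|_e\le2\|Z\|_e.\tag{9}$$

If the ports return a legal tuple, then $\sigma=\tilde c_e$ by (4). Hence $\|\sigma-\tilde c_e\|_e\le2\theta$, and
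$$|\Phi(N)_e-\mu_e(\tilde c_e)|\le5\theta.\tag{10}$$

### B.3 Preservation of the Constraints

For $1\le e<n^2$, we have
$$\mu_e(\tilde s_e)=\mu_{e+1}(\tilde s_e).\tag{11}$$
Indeed, on a product channel, each summand (8) involves only the flag, the tests, the port reading $s_e$, and fewer than $t$ data units. That port is the same in both experiments, and these data units receive independent uniform pairs in both. Transfer gives (11) for $N$.

Put $Z_e=\tilde s_e-\tilde s_{e-1}-\alpha_e\tilde c_e$. We always have $|Z_e|\le3$, and (5) gives $|Z_e|\le2\theta$ on legal tuples. Thus $\|Z_e\|_e\le5\theta$. Similarly, $\|\tilde s_{n^2}\|_{n^2}\le\eta+\theta$.

By (11), the following sum telescopes:
$$\sum_e\alpha_e\mu_e(\tilde c_e)=\mu_{n^2}(\tilde s_{n^2})-\sum_e\mu_e(Z_e).$$
Using (9), (10) and $\sum_e|\alpha_e|\le1$, we conclude that
$$|\varphi(\Phi(N))|\le2(\eta+\theta)+10n^2\theta+5\theta\le3\eta.\qquad∎$$

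## Appendix C. Synthesis

**Lemma C.1.** *Every nonnegative affine function on $\mathsf{NS}$ has the form $N\mapsto\operatorname{Tr}(RN)$ with $R\succeq0$.*

*Proof.* All elements of $\mathsf{NS}$ have the same trace, so the function extends linearly to their real span $V$. Every nonzero PSD element of $V$ is a positive multiple of an element of $\mathsf{NS}$. The extension is therefore nonnegative on these elements.

The completely depolarizing channels show that $V$ contains the identity, which is interior to the PSD cone. By the M. Riesz extension theorem, the functional extends to one that is nonnegative on the whole cone. Such a functional is $\operatorname{Tr}(R\,\cdot)$ with $R\succeq0$. ∎

**Proof of Theorem 4.1.** We write $\|\cdot\|_2$ for the Hilbert–Schmidt norm.

*Normalization.* Choose $A_*\in\mathcal S$ of maximal determinant. Conjugation by $A_*^{-1/2}$ is CP and has a CP inverse, so we may assume $A_*=I$. Differentiating $\log\det(I+\lambda(A-I))$ at $\lambda=0$ shows that $\operatorname{Tr}A\le r$ for all $A\in\mathcal S$.

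Let $\mathcal L$ be the real span of $\mathcal A$. Boundedness implies $0\notin\mathcal A$. Hence $\mathcal A=\{X\in\mathcal L:\nu(X)=1\}$ for a linear functional $\nu$ on $\mathcal L$.

This functional is nonnegative on the PSD elements of $\mathcal L$. Indeed, if $Y\succeq0$ and $\nu(Y)<0$, then $\mathcal S$ contains the unbounded ray $I+\lambda(Y-\nu(Y)I)$. Applying this to $\|X\|_2I\pm X$ gives $|\nu(X)|\le\|X\|_2$. Thus $\nu=\operatorname{Tr}(H_0\,\cdot)$ for some $H_0\in\mathcal L$ with $\|H_0\|_2\le1$.

Let $H_1,\dots,H_p$ be an orthonormal basis of $\mathcal L^\perp$ among the Hermitian matrices, so that $p+1\le r^2$. Let $\Pi$ be the orthogonal projection onto $\mathcal L$.

*Encoding by signs.* Put
$$K=\lceil30r^4/\varepsilon\rceil,\qquad n=2r^2K,\qquad\beta=5r^2/K,\qquad\delta=6\beta.$$
Index $\mathbb C^n$ by $[r]^2\times\{0,1\}\times[K]$. Define a linear map into $r\times r$ matrices by
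$$\Lambda(v)_{ab}=\frac{\sqrt r}{K}\sum_{c=1}^K\big(v_{a,b,0,c}+\mathrm i\,v_{a,b,1,c}\big).$$
With $\Lambda_j$ the image of the $j$-th basis vector, set $\Gamma(M)=\sum_{j,j'}M_{jj'}\Lambda_j\Lambda_{j'}^\dagger$. This is a conjugation followed by a partial trace, so it is CP. It satisfies $\Gamma(vv^\dagger)=\Lambda(v)\Lambda(v)^\dagger$.

For $A\in\mathcal S$, we have $\|A^{1/2}\|_2\le\sqrt r$. An average of $K$ signs approximates any number in $[-1,1]$ within $1/K$. So some $v_A\in\{\pm1\}^n$ satisfies $\|\Lambda(v_A)-A^{1/2}\|_2\le\sqrt2\,r^{3/2}/K$. Consequently,
$$\|\Gamma(v_Av_A^{\mathsf T})-A\|_2\le\frac{2\sqrt2\,r^2}{K}+\frac{2r^3}{K^2}\le\beta.\tag{12}$$

*Decoding.* Let $\mathcal V=\{v_A:A\in\mathcal S\}$, and consider the forms
$$\varphi_0(M)=\operatorname{Tr}(H_0\Gamma(M))-M_{11},\qquad\varphi_a(M)=\operatorname{Tr}(H_a\Gamma(M))\quad(a\in[p]).$$
By (12), $|\varphi_a(vv^{\mathsf T})|\le\beta$ on $\mathcal V$. Since $\|\Lambda_j\Lambda_{j'}^\dagger\|_2\le r/K^2$, we also have $\|\varphi_a\|_1\le n^2r/K^2+1\le5r^5$.

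Apply Proposition 3.2 to the forms $\varphi_a/(5r^5)$, with $\eta=\beta/(5r^5)$. The resulting $T$ and $k$ satisfy the required bound. For all $N\in\mathsf{NS}$, the CP map $\Psi_0=\Gamma\circ\Phi$ satisfies
$$\operatorname{Tr}(H_0\Psi_0(N))\le1+\delta,\qquad|\operatorname{Tr}(H_a\Psi_0(N))|\le\delta\quad(a\in[p]).$$

*Completion.* By Lemma C.1, there are positive linear functionals whose values on $\mathsf{NS}$ are
$$R_0(N)=1+\delta-\operatorname{Tr}(H_0\Psi_0(N)),\qquad R_a^\pm(N)=\tfrac12\big(\delta\pm\operatorname{Tr}(H_a\Psi_0(N))\big).$$
Define
$$\Psi_1(N)=\Psi_0(N)+R_0(N)I+\sum_{a=1}^p\Big(R_a^+(N)(I-H_a)+R_a^-(N)(I+H_a)\Big).$$
This map is CP because $I\pm H_a\succeq0$. On $\mathsf{NS}$,
$$\Psi_1(N)=\Pi\Psi_0(N)+(R_0(N)+p\delta)I\in\mathcal L,\qquad\nu(\Psi_1(N))=1+(p+1)\delta.$$
Hence $\Psi=\Psi_1/(1+(p+1)\delta)$ is a process with values in $\mathcal S$.

Finally, let $N=O_f^{\otimes T}$, where $f$ is the oracle of $v_A$. By (12), $\Pi\Psi_0(N)\succeq A-\beta I$ and $R_0(N)\ge\delta-\beta\ge\beta$. Therefore $\Psi_1(N)\succeq A$. Since $(p+1)\delta\le30r^4/K\le\varepsilon$, we obtain $\Psi(N)\succeq(1-\varepsilon)A$. ∎

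## Appendix D. Communication Complexity

### D.1 Proof of Theorem 5.1

For part 1, take $G_z=W_z$, and let $A_{j,x_j}$ be the tensor product of the Choi matrices of player $j$. In a protocol of cost $c$, these matrices have size at most $2^c$.

For part 2, choose a representation (1) with all $r_j\le r$ and $\sum_jr_j$ minimal. Let $\bar A_j$ be the average of the $A_{j,x_j}$. It is positive definite, since otherwise we could compress factor $j$ to its support.

Put $G=\sum_zG_z$. Define $E_j\succeq0$ by
$$\operatorname{Tr}(E_jX)=\operatorname{Tr}\big[G\,(\bar A_1\otimes\dots\otimes X\otimes\dots\otimes\bar A_s)\big],$$
with $X$ in position $j$. Suppose that $E_ju=0$ for some $u\ne0$. Since the other $\bar A_i$ are positive definite, every $G_z$ annihilates all product vectors with $u$ in position $j$. We could then compress factor $j$ to $u^\perp$, contradicting minimality. So $E_j$ is positive definite.

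Let $\mathcal S_j$ be the set of PSD matrices in the affine hull of the $A_{j,x_j}$. It contains $\bar A_j$, and it is bounded because $\operatorname{Tr}(E_jA)=1$ on it. It is therefore a state space.

Apply Theorem 4.1 to $\mathcal S_j$ with error $\varepsilon/s$, obtaining $\Psi_j$, and give its laboratories to player $j$. Put
$$W_z=(\Psi_1\otimes\dots\otimes\Psi_s)^\dagger(G_z)\succeq0.$$
By multilinearity, $\operatorname{Tr}[G(A_1\otimes\dots\otimes A_s)]=1$ whenever each $A_j$ lies in $\mathcal S_j$. Hence $\sum_z\operatorname{Tr}(W_zN)=1$ for every product channel $N$.

On input $x_j$, player $j$ uses the oracle for $A_{j,x_j}$. Tensor products of PSD matrices respect the order $\succeq$, so
$$P'(z|x)\ge(1-\varepsilon/s)^sP(z|x)\ge(1-\varepsilon)P(z|x).\qquad∎$$

### D.2 Proof of Theorem 5.3

We construct an exactly normalized behaviour of PSD rank $2^{O(\log^2m)}$. Call a nonnegative matrix *small* if its PSD rank satisfies such a bound. Sums of $2^{O(\log^2m)}$ small matrices are small, and so are entrywise products of constantly many. All products below are entrywise.

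For each vertex $v$, define strings $x^v,y^v\in\{0,1\}^m$. For $u\ne v$, put $x^v_u=x_{uv}$ and $y^v_u=y_{uv}\oplus1_{u<v}$, where $uv$ denotes the unordered pair. Put $x^v_v=y^v_v=0$. The edge $uv$ points to $v$ exactly when $x^v_u=y^v_u$.

Let $D_{vu}(x,y)$ be the indicator of $x^v_u\ne y^v_u$. It is small, and $D_{vu}+D_{uv}=1$ for $u\ne v$.

Put $l=\lceil\log m\rceil$. Let $q$ be the least power of two exceeding $10m^2l$, and put $\delta=l/(q-1)\le1/(10m^2)$. Identify the vertices with points of $\{0,1\}^l$. Let $g^v_x$ and $g^v_y$ be the multilinear extensions over $\mathbb F_q$ of $x^v$ and $y^v$, padded with zeros. Define
$$h_v(x,y)=\Pr_{p\in\mathbb F_q^l}\big[g^v_x(p)=g^v_y(p)\big],\qquad H=\sum_vh_v.$$

Both $h_v$ and $1-h_v$ are averages of $q^l$ nonnegative matrices with at most $q$ distinct rows, so they are small. Also, $1-H$ has rank at most $1+mq^{l+1}$, so $(1-H)^2$ is small.

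Next, $D_{vu}(\delta-h_v)$ is small. To see this, for $a\in\mathbb F_q^l$, let $h_{v,a}$ be the fraction of $\lambda\ne0$ at which $g^v_x(u+\lambda a)=g^v_y(u+\lambda a)$. Then $h_v$ is the average of the $h_{v,a}$.

If $D_{vu}=1$, these two univariate polynomials differ at $\lambda=0$, so they agree at no more than $l$ points. Hence $D_{vu}(\delta-h_{v,a})$ is nonnegative. It depends on $x$ only through a polynomial of degree at most $l$, and so has at most $q^{l+1}$ distinct rows. Averaging over $a$ proves the assertion.

For $u\ne v$, it follows that
$$\delta-h_uh_v=D_{vu}(\delta-h_v)+D_{vu}h_v(1-h_u)+D_{uv}(\delta-h_u)+D_{uv}h_u(1-h_v)$$
is small. So is
$$1+m^2\delta-H=(1-H)^2+\sum_vh_v(1-h_v)+\sum_{u\ne v}(\delta-h_uh_v)+m\delta,$$
where the last sum is over ordered pairs.

Therefore $P(1|x,y)=H(x,y)/(1+m^2\delta)$ defines a behaviour, and by (2) its PSD rank is $2^{O(\log^2m)}$.

If there is a sink, then $H\ge1$. Otherwise every vertex $v$ has some $D_{vu}=1$, so $h_v\le\delta$ and $H\le m\delta$. In both cases $P$ is correct with probability at least $9/10$. Theorem 5.1 with $\varepsilon=1/10$ gives an ICO protocol of cost $(\log m)^{O(1)}$ that is correct with probability at least $81/100$. ∎
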